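\documentclass[onecolumn,notitlepage,amsmath,amssymb,aps,pra]{revtex4-1}

\usepackage{amsthm}
\usepackage{algorithmic}
\usepackage{algorithm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Optimal Adaptive Quantum State Tomography with Few Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adaptive quantum state tomography saves copies of an unknown state by using earlier data to choose later measurements. The price is that the experiment must stop, after every round, for analysis and reconfiguration. In this paper, we determine how many rounds are needed. We introduce \textit{Few-Round Quantum State Tomography} (FR-QST), which measures one copy at a time and, in $k$ rounds, learns any $d$-dimensional state of rank at most $r$ to squared Bures distance $\eps$ from $O(dr^2\eps^{-2^k/(2^k-1)})$ copies. We prove that this is optimal up to an absolute constant when $k\le r/8$, and that the exponent is optimal whenever $k<r$. With $\min\{r,\lceil\log_2\log_2(4/\eps)\rceil\}$ rounds, FR-QST uses $O(dr^2/\eps)$ copies, which no amount of further adaptivity can improve. This removes all logarithmic factors from the best previous bounds, and it disproves the conjecture of Chen, Huang, Li, Liu and Sellke that logarithmically many rounds are necessary. For states of unrestricted rank, basis measurements suffice, and the counts from $n$ copies are processed in $O(d^3\min\{d,\log\log n\})$ arithmetic operations, compared with the empirical $O(\log n)$ scaling of neural adaptive tomography. For two qubits, a worst-case error of $O(1/n)$ takes exactly four rounds.
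\end{abstract}

\maketitle

\section{Introduction}

In quantum state tomography (QST), one is given $n$ copies of an unknown $d$-dimensional state and asked for its density matrix. When the error is measured by the infidelity, or equivalently by the squared Bures distance, the small eigenvalues cause the most trouble. They must be estimated to high absolute precision, yet a measurement chosen in advance buries them in the shot noise of the large ones. Non-adaptive schemes that measure one copy at a time therefore need, up to a logarithm, $dr^2/\eps^2$ copies to reach error $\eps$ on all states of rank $r$ \cite{Haah}.

Adaptivity offers a way out, but it moves the data analysis inside the experiment. Adaptive Bayesian tomography \cite{Huszar} has to maintain a posterior distribution between measurements, which is slow. Quek, Fort and Ng \cite{QFN} replaced the Bayesian update by a trained recurrent network. In two-qubit simulations, their Neural Adaptive QST (NA-QST) matched the accuracy of the Bayesian scheme with a runtime growing like $\log n$. Both findings are empirical. They raise the question of how little adaptation and processing are enough for the best possible accuracy.

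For a qubit, two rounds of measurements give error $O(1/n)$ \cite{Bagan,Mahler,FO}. Two-round schemes have been extended to higher dimensions \cite{Pereira,Xiao}, where they give error $O(1/n)$ for each fixed state as $n\to\infty$. The best guarantees we know that hold uniformly over states are due to Chen, Huang, Li, Liu and Sellke \cite{CHLLS} and to Flammia and O'Donnell \cite{FO}. Their algorithms repeatedly learn the largest remaining eigenvalues and project them away. This takes logarithmically many rounds and $\tilde O(dr^2/\eps)$ copies, where the tilde hides logarithmic factors. Chen \textit{et al.}\ conjectured that logarithmically many rounds are necessary for the optimal rate. On the other side, Nayak and Zhou \cite{NZ} recently proved that $\Omega(dr^2/\eps)$ copies are needed however many rounds are allowed (for $r=d$, see also Refs.~\cite{CHLLS,Keskin}).

In this paper, we close the logarithmic gap in the number of copies, disprove the conjecture, and find the trade-off between copies and rounds. We call our algorithm \textit{Few-Round Quantum State Tomography} (FR-QST). It re-estimates the whole state in every round, with a measurement whose noise is small wherever the previous estimate is small. Each round then takes the square root of the factor by which the error exceeds its optimal value. We also prove a lower bound showing that no protocol can make faster progress.

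Some of our ingredients have precedents. Our measurement combines the uniform measurement analyzed by Gu\c{t}\u{a} \textit{et al.}\ \cite{Guta} with the familiar measurement of matrix elements pair by pair, used for instance in Ref.~\cite{FO}. The exponent $2^k/(2^k-1)$ occurs in batched bandit problems \cite{Perchet}. It also occurs in the work of Chen, Gong, Ye and Zhang \cite{CGYZ} on learning bosonic Gaussian states with Gaussian measurements. Their lower bound, like ours, follows the Fisher information from round to round, in their case for a single squeezing angle. Fisher information also underlies Ref.~\cite{NZ}. What is new here is the rank-adapted measurement with its error analysis, and a lower bound in which each scale of the spectrum hides the next.

\section{Few-Round Quantum State Tomography (FR-QST)}

\subsection{Basic definitions}

The unknown state $\rho$ acts on $\mathbb C^d$, $d\ge2$, and has rank at most a known number $r\le d$. The choice $r=d$ covers all states. Its eigenvalues are $\lambda_1\ge\lambda_2\ge\cdots$, with $\lambda_{r+1}=0$. We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and trace norms, and $|\cdot|$ for the length of a vector.

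A \textit{$k$-round protocol} measures each copy separately, with an arbitrary positive operator-valued measure (POVM), in $k$ successive batches. The size of a batch and the POVMs in it may depend on private randomness and on the outcomes of earlier batches. Different copies in a batch may receive different POVMs. Thus $k=1$ is non-adaptive tomography.

For positive semidefinite matrices $A$ and $A'$, the Bures distance is given by
\begin{equation}\label{eq:bures}
d_B^2(A,A')=\Tr A+\Tr A'-2\|\sqrt A\sqrt{A'}\|_1=\min_{U\ \mathrm{unitary}}\|X-X'U\|_F^2 ,
\end{equation}
where $X$ and $X'$ are any two matrices of equal size with $XX^\dagger=A$ and $X'X'^\dagger=A'$ \cite{BJL}. For states with fidelity $F=\|\sqrt A\sqrt{A'}\|_1^2$, one has $1-F\le d_B^2\le 2(1-F)$.

For a Hermitian matrix $L$, the \textit{truncation} $L_{[j]}$ keeps those of the $j$ largest eigenvalues that are positive, and sets all other eigenvalues to zero.

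\subsection{Overview of the algorithm}

We first give the idea informally, for $r=d$. Suppose that $n$ copies are used to measure the matrix elements of $\rho$ pair by pair in some basis. The estimate of $\rho_{ab}$ has variance about $d(\rho_{aa}+\rho_{bb})/n$, so it is precise wherever the diagonal is small. Suppose also that the basis resolves the spectrum down to a level $\delta$, in the sense that the diagonal part of $\rho$ is at most a constant times $\rho+\delta I$. On the eigenvalues below $\delta$, the noise is then a random matrix of norm about $\sqrt{\kappa\delta}$, where $\kappa=d^2/n$. The eigenbasis of the new estimate therefore has the improved resolution
\[
\delta\ \longrightarrow\ \sqrt{\kappa\delta}.
\]
After $k$ rounds, the ratio $\delta/\kappa$ has been raised to the power $2^{-k}$. Moreover, until $\delta$ reaches $\kappa$, every round resolves at least one more eigenvalue. Hence $r$ rounds always suffice.

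\subsection{Detailed description of the algorithm}\label{sec:detail}

The measurement is specified by \textit{blocks} and \textit{weights}. The blocks are orthogonal projectors $\Pi_a$ that sum to $I$. The weights are numbers $w_a\ge1/(2r)$ that sum to $1$. Define
\[
V_{ab}=\sqrt{w_b}\,\Pi_a+\sqrt{w_a}\,\Pi_b\quad(a<b),\qquad V_{aa}=\sqrt{w_a}\,\Pi_a ,
\]
so that $\sum_{a\le b}V_{ab}^2=I$. Let $I_{ab}$ project onto the range of $V_{ab}$, and let $m$ be its rank. An outcome consists of a label $(a,b)$ and a unit vector $u$ in this range, and has POVM element
\begin{equation}\label{eq:povm}
m\,V_{ab}\,uu^\dagger\,V_{ab}\,\mathrm du .
\end{equation}
The probability measure $\mathrm du$, and a matrix $Y$ attached to the outcome, are chosen as follows.
\begin{enumerate}
\item If $a<b$ and both blocks are one-dimensional, spanned by unit vectors $f_a$ and $f_b$, then $\mathrm du$ is uniform on the four vectors $(f_a+\omega f_b)/\sqrt2$ with $\omega\in\{\pm1,\pm i\}$, and $Y=2uu^\dagger$.
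\item Otherwise, $\mathrm du$ is uniform on the unit sphere of the range, and $Y=(m+1)uu^\dagger-I_{ab}$.
\end{enumerate}
The \textit{snapshot} of the outcome is
\[
X=\frac{\Pi_aY\Pi_b+\Pi_bY\Pi_a}{\sqrt{w_aw_b}}\quad(a<b),\qquad X=\frac{Y}{w_a}\quad(a=b).
\]

Snapshots are unbiased. Indeed, for $\sigma=V_{ab}\rho V_{ab}$ we have
\[
\int m\,(u^\dagger\sigma u)\,\Pi_aY\Pi_b\,\mathrm du=\Pi_a\sigma\Pi_b=\sqrt{w_aw_b}\,\Pi_a\rho\Pi_b .
\]
In the first case, this follows by summing over $\omega$. In the second, it follows from $\int m(u^\dagger\sigma u)uu^\dagger\mathrm du=(\sigma+I_{ab}\Tr\sigma)/(m+1)$. Summing over labels gives $\E X=\rho$.

Algorithm~\ref{alg} iterates this measurement, with $C_0=11000$. We have not optimized any constants.

\begin{figure}[ht]
\begin{algorithm}[H]
\caption{FR-QST}\label{alg}
\begin{algorithmic}
\REQUIRE Rank bound $r$, number of rounds $k\le r$, resolution $0<\kappa\le1/r$, failure probability $\xi$.
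\ENSURE A state $\hat\rho$ of rank at most $r$.
\STATE Start with the single block $I$, of weight $1$.
\FOR{$t=1,\dots,k$}
\STATE Set $\kappa_t=4^{k-t}\kappa$, $\ \xi_t=2^{t-k-1}\xi$ and $M_t=\lceil C_0r[5d+\ln(2/\xi_t)]/\kappa_t\rceil$.
\STATE Measure $M_t$ copies with the POVM \eqref{eq:povm}. Let $L$ be the mean of these $M_t$ snapshots.
\STATE Find orthonormal eigenvectors $f_1,\dots,f_d$ of $L$, in order of decreasing eigenvalue.
\IF{$r<d$}
\STATE Take as blocks $f_af_a^\dagger$ for $a\le r$, each of weight $1/(2r)$, and $I-\sum_{a\le r}f_af_a^\dagger$, of weight $1/2$.
\ELSE
\STATE Take as blocks $f_af_a^\dagger$ for $a\le d$, each of weight $1/d$.
\ENDIF
\ENDFOR
\STATE Return $\hat\rho=L_{[r]}/\Tr L_{[r]}$, or any pure state if $L_{[r]}=0$.
\end{algorithmic}
\end{algorithm}
\end{figure}

\section{Methodology}

All our results are analytical, and they concern the worst case over states. Our figure of merit is $n_k(d,r,\eps)$. This is the least $n$ for which some $k$-round protocol, using at most $n$ copies, achieves $d_B^2(\rho,\hat\rho)\le\eps$ with probability at least $2/3$ for every $\rho$ of rank at most $r$. We write
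\[
\alpha_k=\frac{2^k}{2^k-1},\qquad\text{so that}\quad \alpha_1=2,\quad\alpha_2=\tfrac43,\quad\alpha_3=\tfrac87,\ \dots
\]
We compare against three benchmarks.
\begin{enumerate}
\item Unlimited adaptivity.

By Theorem 1.1 of Ref.~\cite{NZ}, any adaptive single-copy protocol that achieves $\|\rho-\hat\rho\|_1\le\eps'$ with probability $2/3$ on all states of rank at most $r$ uses $\Omega(dr^2/\eps'^2)$ copies, provided $\eps'$ is below an absolute constant. Since $\|\rho-\hat\rho\|_1\le2d_B(\rho,\hat\rho)$, there is an absolute $c'>0$ such that
\begin{equation}\label{eq:NZ}
n_k(d,r,\eps)\ge c'dr^2/\eps
\end{equation}
for all $k$ and all $\eps$ below an absolute constant.

\item Previous adaptive guarantees.

The algorithms of Refs.~\cite{CHLLS,FO} use $\tilde O(dr^2/\eps)$ copies and logarithmically many rounds.

\item Processing time.

NA-QST works from the outcome counts of each batch, and its observed runtime at $d=4$ is $O(\log n)$ \cite{QFN}. We likewise take the counts as input. We count arithmetic operations, charging the usual $O(d^3)$ for a diagonalization.
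\end{enumerate}

\section{Results}

\subsection{How much does each round help?}

Our first result is the guarantee for FR-QST. It is proved in Appendix~\ref{app:upper}.

\begin{theorem}\label{thm:upper}
Let $1\le k\le r\le d$ and $0<\eps,\xi<1$. Put $\alpha=\alpha_k$ if $k<r$, and $\alpha=1$ if $k=r$. There is an absolute constant $C$ such that FR-QST with $\kappa=(\eps/C)^\alpha/r$ uses
\[
O\!\left(\frac{r^2\,[d+\ln(1/\xi)]}{\eps^{\alpha}}\right)
\]
copies and achieves $d_B^2(\rho,\hat\rho)\le\eps$ with probability at least $1-\xi$, for every $\rho$ of rank at most $r$. The implied constant is absolute.
\end{theorem}

Our second result applies to every protocol, whether Bayesian, neural or otherwise. It is proved in Appendix~\ref{app:lower}.

\begin{theorem}\label{thm:lower}
(a) There are absolute constants $c,\eps_0>0$ such that, for $8k\le r\le d$ and $\eps\le\eps_0$,
\[
n_k(d,r,\eps)\ge c\,dr^2\eps^{-\alpha_k}.
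\]
(b) There are $c_k,\eps_k>0$, depending only on $k$, such that, for $k<r<8k$, $r\le d$ and $\eps\le\eps_k$,
\[
n_k(d,r,\eps)\ge c_k\,dr^2\eps^{-\alpha_k}/\ln^2(1/\eps).
\]
\end{theorem}

Together, the theorems give $n_k=\Theta(dr^2\eps^{-\alpha_k})$ for $k\le r/8$, with constants independent of all four parameters. A single adaptation, for example, lowers the cost from $dr^2/\eps^2$ to $dr^2/\eps^{4/3}$.

\subsection{How many rounds give optimal accuracy?}

\begin{corollary}\label{cor}
For $\eps$ below an absolute constant, the copy complexity of adaptive single-copy tomography is $\Theta(dr^2/\eps)$, and it is attained in $\min\{r,\lceil\log_2\log_2(4/\eps)\rceil\}$ rounds. Conversely, fix $A\ge1$ and suppose that $n_k(d,r,\eps)\le A\,dr^2/\eps$. Then
\[
k\ge\min\{r/8,\ \log_2\log_2(1/\eps)-O_A(1)\},
\]
and $k\ge r$ once $\eps$ is small enough in terms of $A$ and $r$.
\end{corollary}

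\begin{proof}
We have $\eps^{-\alpha_k}=\eps^{-1}\eps^{-1/(2^k-1)}$, and the last factor is at most $2$ when $2^k\ge\log_2(4/\eps)$. The first claim now follows from Theorem~\ref{thm:upper} and Eq.~\eqref{eq:NZ}. For the converse, if $k\le r/8$ then Theorem~\ref{thm:lower}(a) gives $\eps^{-1/(2^k-1)}\le A/c$, which is the stated bound on $k$. Finally, for each of the finitely many $k<r$, Theorem~\ref{thm:lower} shows that $\eps\,n_k/(dr^2)\to\infty$ as $\eps\to0$, uniformly in $d$.
\end{proof}

The number of rounds needed for the optimal rate is thus $\Theta(\min\{r,\log\log(1/\eps)\})$. This is exponentially fewer than conjectured in Ref.~\cite{CHLLS}.

For two qubits ($d=r=4$), the best worst-case errors with one, two and three rounds are $n^{-1/2}$, $n^{-3/4}$ and $n^{-7/8}$, up to logarithms. With four rounds the error is $\Theta(1/n)$. There is no conflict with the two-round results of Refs.~\cite{Pereira,Xiao}, which fix the state and let $n$ grow. Our hard states have small eigenvalues that depend on $n$, and they show that such results cannot hold uniformly over states once $d\ge3$.

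\subsection{Basis measurements and runtime}

When $r=d$, FR-QST can be run with projective measurements alone. With $d$ one-dimensional blocks of weight $1/d$, the POVM \eqref{eq:povm} is the uniform mixture of $2d$ orthonormal bases. These are indexed by $s\in\mathbb Z_d$ and $\omega\in\{1,i\}$. The basis $(s,\omega)$ consists of the vectors $(f_a\pm\omega f_b)/\sqrt2$ with $a<b$ and $a+b\equiv s$, and the vectors $f_a$ with $2a\equiv s\pmod d$.

The \textit{basis variant} of FR-QST uses such blocks in the first round too, taking the computational basis for the $f_a$. It rounds each $M_t$ up to a multiple of $2d$ and divides the copies equally among the bases.

\begin{theorem}\label{thm:basis}
Take $\kappa=\eps/(Cd)$ and $k=\min\{d,\lceil\log_2\log_2(1/\kappa)\rceil\}$. For every state, the basis variant achieves $d_B^2(\rho,\hat\rho)\le\eps$ with probability at least $1-\xi$, using $n=O(d^2[d+\ln(1/\xi)]/\eps)$ copies. Given the outcome counts, it chooses all its measurements and computes $\hat\rho$ in $O(d^3\min\{d,\log\log n\})$ arithmetic operations.
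\end{theorem}

The proof is in Appendix~\ref{app:upper}. In any fixed dimension, the operation count is bounded independently of $n$. For two qubits, the whole procedure uses at most $32$ bases and four diagonalizations of $4\times4$ matrices, and it needs no training.

Our bases can be entangled between the qubits of one copy, whereas the simulations in Ref.~\cite{QFN} use product POVMs. The limitations of product measurements have been studied in Ref.~\cite{Struchalin}, and a standard two-point argument shows that they cannot give a worst-case error of $O(1/n)$. Let $S$ project onto the singlet, and put $\rho_\theta=(1-\theta)(I-S)/3+\theta S$. Every product unit vector $u$ has $u^\dagger Su\le1/2$, so the likelihood ratio of $\rho_\theta$ to $\rho_0$ lies in $[1-\theta,1+2\theta]$ for every product outcome. By the chain rule, the relative entropy between the two distributions of data is at most $4n\theta^2$, however the measurements are adapted. But $d_B^2(\rho_0,\rho_\theta)\ge\theta$, so for $\theta=5\eps$ a successful protocol distinguishes the two states. Pinsker's inequality then forces $n=\Omega(1/\eps^2)$.

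\section{Conclusions}

We have shown that the optimal number of copies for single-copy tomography in Bures distance is $\Theta(dr^2/\eps)$, and that $\Theta(\min\{r,\log\log(1/\eps)\})$ rounds are necessary and sufficient to attain it. With a fixed number $k<r$ of rounds, the optimal power of $1/\eps$ is $2^k/(2^k-1)$. The adaptation rule that achieves these rates is a single diagonalization per round.

Several questions remain. For $k<r<8k$, our bounds differ by a factor $\ln^2(1/\eps)$ and a constant depending on $k$. We have assumed ideal measurements. Our constants are large, and we have run no simulations, so we make no claim about how FR-QST compares with NA-QST at a particular finite $n$. Finally, the low-rank version has continuous outcomes, whose snapshots must be accumulated copy by copy. It would be useful to have a version with few settings, as in Theorem~\ref{thm:basis}.

\appendix

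\section{Accuracy of FR-QST}\label{app:upper}

\subsection{The noise in one round}

Given blocks and weights, define
\[
D=\sum_aD_a\Pi_a,\qquad D_a=\frac{\Tr(\Pi_a\rho)}{2rw_a}.
\]

\begin{lemma}\label{lem:noise}
Let $\delta\ge\kappa>0$, and suppose that
\begin{equation}\label{eq:hyp}
D\preceq4\rho+6\delta I .
\end{equation}
Let $L$ be the mean of $M\ge C_0r[5d+\ln(2/\xi)]/\kappa$ snapshots. With probability at least $1-\xi$,
\begin{equation}\label{eq:noise}
L=\rho+\sqrt\rho\,\Gamma+\Gamma^\dagger\sqrt\rho+E,\qquad\|\Gamma\|\le\sqrt\kappa,\quad\|E\|\le2\sqrt{\kappa\delta}.
\end{equation}
\end{lemma}

\begin{proof}
We first bound moments, following Ref.~\cite{Guta}. Condition on a label $(a,b)$, and let $x,y$ be unit vectors in the range of $I_{ab}$. In the continuous case, $u$ has density $m\,u^\dagger\sigma u$ for some state $\sigma$. H\"older's inequality, applied to each pure component of $\sigma$, gives for integers $p\ge1$
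\[
\E|x^\dagger u|^{2p}\le m\int|x^\dagger u|^{2p+2}\,\mathrm du=\frac{(p+1)!\,m!}{(m+p)!}\le\frac{2^pp!}{(m+1)^p}.
\]
The Cauchy--Schwarz and Minkowski inequalities then yield
\begin{equation}\label{eq:mom}
\E|x^\dagger Yy|^p\le3^pp! .
\end{equation}
This also holds in the four-outcome case, where $\|Y\|=2$.

Put $c_a=\sqrt{D_a+\kappa}$, and define the linear map $\Phi(X)=\sum_{a,b}\Pi_aX\Pi_b/(c_a+c_b)$. Fix a unit vector $v$, write $v_a=|\Pi_av|$, and let $\zeta=v^\dagger\Phi(X)v$ for a snapshot $X$. By Eq.~\eqref{eq:mom},
\[
\E\big[|\zeta|^p\,\big|\,(a,b)\big]\le p!\,s_{ab}^p,\qquad s_{ab}=\frac{6v_av_b}{\sqrt{w_aw_b}\,(c_a+c_b)}\le\frac{6r}{\sqrt\kappa}.
\]
The label $(a,b)$ has probability $q_{ab}=\Tr(V_{ab}^2\rho)\le2rw_aw_b(D_a+D_b)$. Hence $\sum_{a\le b}q_{ab}s_{ab}^2\le72r\sum_{a\le b}v_a^2v_b^2\le72r$, and
\begin{equation}\label{eq:bern}
\E|\zeta|^p\le\frac{p!}2\,(144r)\left(\frac{6r}{\sqrt\kappa}\right)^{p-2}\qquad(p\ge2).
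\end{equation}

We use Bernstein's inequality in the following form \cite[Theorem 2.10]{BLM}. If independent real variables satisfy $\sum_i\E|\zeta_i|^p\le\frac{p!}2\nu b^{p-2}$ for all integers $p\ge2$, then $|\sum_i(\zeta_i-\E\zeta_i)|\le\sqrt{2\nu z}+bz$ with probability at least $1-2e^{-z}$. Take $z=5d+\ln(2/\xi)$ and $H=\Phi(L-\rho)$. With this probability,
\[
|v^\dagger Hv|\le\left(\sqrt{288/C_0}+6/C_0\right)\sqrt\kappa\le\sqrt\kappa/6 .
\]
The unit sphere has a $1/4$-net of at most $9^{2d}\le e^{5d}$ points. As $H$ is Hermitian, $\|H\|$ is at most twice the maximum of $|v^\dagger Hv|$ on the net. So $\|H\|\le\sqrt\kappa/3$ with probability at least $1-\xi$.

By the definition of $\Phi$, we have $L-\rho=(D+\kappa I)^{1/2}H+H(D+\kappa I)^{1/2}$. Set $\Gamma=(\rho+\delta I)^{-1/2}(D+\kappa I)^{1/2}H$. Since $D+\kappa I\preceq9(\rho+\delta I)$, we get $\|\Gamma\|\le\sqrt\kappa$, and
\[
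L-\rho=(\rho+\delta I)^{1/2}\Gamma+\Gamma^\dagger(\rho+\delta I)^{1/2}.
\]
Equation~\eqref{eq:noise} follows because $\|(\rho+\delta I)^{1/2}-\sqrt\rho\|\le\sqrt\delta$.
\end{proof}

\subsection{The effect of truncation}

We measure progress with an operator-norm version of the Bures distance,
\[
\beta(A,A')=\min_{U\ \mathrm{unitary}}\|\sqrt A-\sqrt{A'}\,U\| .
\]
It is symmetric and satisfies the triangle inequality. By the polar decomposition, $\beta(XX^\dagger,X'X'^\dagger)\le\|X-X'\|$ for all $d\times d$ matrices $X,X'$. We need four further properties.
\begin{enumerate}
\item[(i)] $A\preceq2A'+2\beta(A,A')^2I$.
\item[(ii)] If $A$ and $A'$ have rank at most $r$, then $d_B^2(A,A')\le2r\beta(A,A')^2$.
\item[(iii)] $\beta(A,A')\le\|A-A'\|^{1/2}$.
\item[(iv)] If $A$ and $A'$ have rank at most $j$, and the $j$th eigenvalue of $A$ is at least $g>0$, then $\beta(A,A')\le3\|A-A'\|/\sqrt g$.
\end{enumerate}
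Property (i) follows by squaring $|\sqrt Av|\le|\sqrt{A'}v|+\beta|v|$. Property (ii) holds because $\sqrt A-\sqrt{A'}U$ has rank at most $2r$. For (iii), operator monotonicity of the square root gives $\sqrt A\preceq\sqrt{A'}+\|A-A'\|^{1/2}I$, and the same with $A$ and $A'$ exchanged.

Property (iv) follows from (iii) when $\|A-A'\|\ge g/2$. Otherwise, all nonzero eigenvalues of $A$ and $A'$ are at least $g/2$. Let $P$ and $P'$ be their support projectors, and let $\Delta=\sqrt A-\sqrt{A'}$. From $\sqrt A\,\Delta+\Delta\sqrt{A'}=A-A'$ we obtain
\[
P\Delta=\int_0^\infty Pe^{-s\sqrt A}(A-A')e^{-s\sqrt{A'}}\,\mathrm ds,\qquad\text{so}\qquad\|P\Delta\|\le\sqrt{2/g}\,\|A-A'\| .
\]
The same bound holds for $\|\Delta P'\|$. Since $\Delta=P\Delta+(I-P)\Delta P'$, property (iv) follows.

\begin{lemma}\label{lem:trunc}
Suppose that Eq.~\eqref{eq:noise} holds with $\delta\ge\kappa$, and let $C_1=1300$. Then
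\begin{align}
\beta(L_{[r]},\rho)^2&\le12\sqrt{\kappa\delta},\label{eq:sqrt}\\
\beta(L_{[j]},\rho)^2&\le C_1\left(\lambda_{j+1}+\kappa+\kappa\delta/\lambda_j\right)\qquad\text{if } j\le r\text{ and }\lambda_j\ge4\kappa.\label{eq:gap}
\end{align}
\end{lemma}

\begin{proof}
Let $P$ project onto $j$ leading eigenvectors of $\rho$, and let $Q=I-P$. Put $B=(\sqrt\rho+\Gamma^\dagger)P$ and $y=\sqrt{\lambda_{j+1}}+\sqrt\kappa$. Then $\beta(BB^\dagger,\rho)\le\|B-\sqrt\rho\|\le y$. Also
\[
L-BB^\dagger=\rho Q+\sqrt\rho\,Q\Gamma+\Gamma^\dagger Q\sqrt\rho-\Gamma^\dagger P\Gamma+E
\]
has norm at most $\tau=y^2+2\sqrt{\kappa\delta}$. The matrix $BB^\dagger$ is positive semidefinite of rank at most $j$. By Weyl's inequality, every eigenvalue of $L$ discarded in forming $L_{[j]}$ therefore lies in $[-\tau,\tau]$. Hence $\|L_{[j]}-BB^\dagger\|\le2\tau$.

For $j=r$, we have $y=\sqrt\kappa$ and $\tau\le3\sqrt{\kappa\delta}$. Property (iii) gives $\beta(L_{[r]},\rho)\le(1+\sqrt6)(\kappa\delta)^{1/4}$, which implies Eq.~\eqref{eq:sqrt}.

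If $\lambda_j\ge4\kappa$, then the $j$th singular value of $B$ is at least $\sqrt{\lambda_j}/2$, and $y\le\frac32\sqrt{\lambda_j}$. Property (iv) gives
\[
\beta(L_{[j]},\rho)\le y+12\tau/\sqrt{\lambda_j}\le19\sqrt{\lambda_{j+1}}+19\sqrt\kappa+24\sqrt{\kappa\delta/\lambda_j}.
\]
Equation~\eqref{eq:gap} follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:next}
If $\beta(L_{[j]},\rho)^2\le\delta$ for some $j\le r$, then the blocks and weights that Algorithm~\ref{alg} builds from $L$ satisfy Eq.~\eqref{eq:hyp}.
\end{lemma}

\begin{proof}
The matrix $T=L_{[j]}$ is diagonal in the basis $\{f_a\}$ and vanishes on $f_a$ for $a>r$. By (i), $\rho\preceq2T+2\delta I$. For $a\le r$, this gives $D_a\le f_a^\dagger\rho f_a\le2f_a^\dagger Tf_a+2\delta$. If $r<d$, the remaining block $\Pi$ satisfies $\Pi\rho\Pi\preceq2\delta\Pi$. Since $\Pi\rho\Pi$ has rank at most $r$, the coefficient of $\Pi$ in $D$ is $\Tr(\Pi\rho)/r\le2\delta$. Thus $D\preceq2T+2\delta I\preceq4\rho+6\delta I$, using (i) again.
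\end{proof}

Note that the algorithm does not need to know the index $j$ in Lemma~\ref{lem:next}.

\subsection{Iterating the rounds}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We choose numbers $\delta_0,\dots,\delta_k$ with $\delta_{t-1}\ge\kappa_t$ and prove two statements by induction on $t$. First, round $t$ satisfies Eq.~\eqref{eq:hyp} with $\delta=\delta_{t-1}$. Second, its mean snapshot satisfies $\beta(L_{[j]},\rho)^2\le\delta_t$ for some $j\le r$. By Lemma~\ref{lem:next}, the second statement for round $t$ implies the first for round $t+1$. In round $1$ we have $D=I/(2r)$, so any $\delta_0\ge1/r$ will do.

In each round we apply Lemma~\ref{lem:noise} with $\kappa_t$ and $\xi_t$, conditionally on the past. The total failure probability is at most $\sum_t\xi_t\le\xi$. Recall that $\kappa_{t-1}=4\kappa_t$.

\textit{Case $k<r$.} Take
\begin{equation}\label{eq:delta1}
\delta_t=576\,\kappa_t\,(r\kappa)^{-2^{-t}}.
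\end{equation}
Then $\delta_0\ge1/r$ and $12\sqrt{\kappa_t\delta_{t-1}}=\delta_t$. Equation~\eqref{eq:sqrt} completes the induction with $j=r$. At the end, $r\delta_k=576(r\kappa)^{1/\alpha_k}$.

\textit{Case $k=r$.} Let $C_2=C_1(C_1+2)$, and take
\begin{equation}\label{eq:delta2}
\delta_t=C_1\lambda_{t+1}+C_2\kappa_t .
\end{equation}
Then $\delta_0\ge\lambda_1\ge1/r$, and $\delta_{t-1}=C_1\lambda_t+4C_2\kappa_t$. If $\lambda_t\ge4C_2\kappa_t$, then $\delta_{t-1}/\lambda_t\le C_1+1$, and Eq.~\eqref{eq:gap} gives
\[
\beta(L_{[t]},\rho)^2\le C_1\lambda_{t+1}+C_1(C_1+2)\kappa_t=\delta_t .
\]
Otherwise $\delta_{t-1}\le4C_2(C_1+1)\kappa_t$, and Eq.~\eqref{eq:sqrt} gives
\[
\beta(L_{[r]},\rho)^2\le24\sqrt{C_2(C_1+1)}\,\kappa_t\le C_2\kappa_t\le\delta_t .
\]
In the last round, $t=r$, both alternatives concern $L_{[r]}$, and $r\delta_k=C_2r\kappa$.

Set $C=8C_2$. In both cases, (ii) shows that the final $T=L_{[r]}$ satisfies $d_B^2(T,\rho)\le2r\delta_k\le\eps/4$. In particular, $T\ne0$. By Eq.~\eqref{eq:bures}, $d_B(T,\hat\rho)=|\sqrt{\Tr T}-1|\le d_B(T,\rho)$. Hence $d_B^2(\rho,\hat\rho)\le\eps$. The number of copies is
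\[
\sum_tM_t\le k+\frac{C_0r}\kappa\sum_{i\ge0}4^{-i}\big[5d+\ln(1/\xi)+(i+2)\ln2\big]=O\!\left(\frac{r[d+\ln(1/\xi)]}{\kappa}\right).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
When the copies are divided equally among the bases, the snapshots remain independent. Their means and moments, averaged over the copies, equal those under the POVM \eqref{eq:povm}. Bernstein's inequality uses only these averages, so Lemma~\ref{lem:noise} still holds. Rounding the batch sizes costs at most $2d^2$ copies.

In the first round we now have $D\preceq\lambda_1I$. If $k=d$, the induction with Eq.~\eqref{eq:delta2} applies unchanged, since $\delta_0\ge\lambda_1$. If $k<d$, replace Eq.~\eqref{eq:delta1} by $\delta_t=576\kappa_t\kappa^{-2^{-t}}$. This obeys the same recursion, has $\delta_0\ge1$, and gives $\delta_k\le1152\kappa$ by the choice of $k$. The bounds on the error and on $n$ follow as before.

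In each round, $L$ is read off from $2d^2$ counts and diagonalized, and the next bases are formed from its eigenvectors. This takes $O(d^3)$ operations. Since $n\ge1/\kappa$, there are at most $\min\{d,\lceil\log_2\log_2n\rceil\}$ rounds.
\end{proof}

\section{The limit on $k$-round protocols}\label{app:lower}

We prove Theorem~\ref{thm:lower} with a random state made of layers $0,1,\dots,k$ of rapidly decreasing weight. To see layer $t$, a measurement must be nearly orthogonal to layer $t-1$. We show by induction that too little is known about layer $t-1$ before round $t$ to arrange this. After $k$ rounds, layer $k$ is therefore still unknown.

\subsection{The hard ensemble}

We treat the two parts of the theorem together. Let $K\ge1$ be a constant fixed below. It is absolute in case (a) and depends only on $k$ in case (b). Put $\eta=(K\eps)^{\alpha_k}$, so that $\eta^{1-2^{-k}}=K\eps$ and $\eta\le K^2\eps^{\alpha_k}$. Taking $\eps_0$ and $\eps_k$ small, we have $\eta\le1/1600$. We may also assume
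\begin{equation}\label{eq:sep}
\eta^{2^{-k}}\le1/4 .
\end{equation}
In case (b), this holds when $\eps_k$ is small. If it fails in case (a), then $K\eps<4\eta$, so $\eps^{-\alpha_k}\le4K/\eps$, and the claim follows from Eq.~\eqref{eq:NZ}.

Define the layer ranks $m_t$, and two auxiliary numbers $\bar r$ and $\Lambda$, by
\[
\begin{array}{lllll}
\text{(a)}\quad&m_0=2,\quad&m_t=1+\lceil2^{t-k}r/4\rceil,\quad&\bar r=r,\quad&\Lambda=1;\\[2pt]
\text{(b)}&m_0=1,&m_t=1,&\bar r=1,&\Lambda=\ln^2(e/\eta),
\end{array}
\]
where $1\le t\le k$. In case (a), $\sum_{t<k}m_t\le2k+r/4\le r/2$ and $m_k\le2+r/4\le r/2$. So in both cases $\sum_{t\le k}m_t\le r$. The number $d'=d-\sum_{t<k}m_t$ satisfies $d'\ge m_k$, with $d/d'\le2$ in case (a) and $d/d'\le k+1$ in case (b). For $t\ge1$, the numbers $N_t=2m_t$ are nondecreasing and satisfy $2^{t-k-1}\bar r\le N_t\le2\bar r$.

Let $P$ be a uniformly random projector of rank $m_0$. For $1\le t\le k$, let $G_t\in\mathbb C^{d\times m_t}$ have independent standard normal real and imaginary parts. All these are independent. The state is
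\[
\rho=\frac WZ,\qquad W=\frac P{m_0}+\sum_{t=1}^k\ell_tG_tG_t^\dagger,\qquad Z=\Tr W,\qquad\ell_t=\frac{2^{t-k}\eta^{1-2^{-t}}}{d\bar r}.
\]
It has rank at most $r$. We have $Z\ge1$ and $\E Z-1=\sum_td\ell_tN_t\le4\sqrt\eta\le0.1$. Direct substitution and Eq.~\eqref{eq:sep} give
\begin{equation}\label{eq:ell}
d\ell_1^2\le\frac\eta{d\bar r^2},\qquad\text{and for }t\ge2,\qquad
\frac{\ell_t}{\ell_{t-1}}=2\eta^{2^{-t}}\le\frac12,\qquad\frac{\ell_t^2}{\ell_{t-1}N_{t-1}}\le\frac{8\eta}{d\bar r^2}.
\end{equation}

We will show that a $k$-round protocol with
\begin{equation}\label{eq:n}
n\le\frac{d\bar r^2}{1600\Lambda\eta}
\end{equation}
copies succeeds with probability at most $0.4$ on this ensemble. This proves both parts of the theorem, since in case (b) the factor $r^2<64k^2$ can be absorbed into $c_k$.

\subsection{The information gained in each round}

As we are bounding an average success probability, we may fix the protocol's private randomness. We may give every round exactly $n$ copies, since extra outcomes can be ignored. We may also refine each POVM to rank one. A POVM is then a measure $\mu$ on outcomes, each carrying a unit vector $u$, with $\int uu^\dagger\mathrm d\mu=I$. Its total mass is $d$. The data $\mathcal D_t$ from the first $t$ rounds have density $\mathcal L_t=\prod_iu_i^\dagger\rho u_i$ with respect to a measure that does not depend on $\rho$.

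We regard complex vectors and matrices as real vectors. For $s\ge1$, define the score and the Fisher information per coordinate of layer $s$ by
\[
S_s^{(t)}=\nabla_{G_s}\ln\mathcal L_t,\qquad R_s^{(t)}=\frac{\E\|S_s^{(t)}\|_F^2}{dN_s},\qquad R_s^{(0)}=0 .
\]
The expectation is over both the state and the data. Because $Z\ge1$, the likelihood is smooth in the $G_s$, with bounded gradient. Being nonnegative, it has zero gradient wherever it vanishes.

\begin{lemma}\label{lem:fisher}
If Eq.~\eqref{eq:n} holds, then $R_s^{(t)}\le(\ell_s/\ell_t)^2$ for $1\le t\le s\le k$. In particular, $R_k^{(k)}\le1$.
\end{lemma}

\begin{proof}
\textit{Step 1: the increment.} For a unit vector $u$, write $g_s=G_s^\dagger u\in\mathbb R^{N_s}$ and $q=u^\dagger Wu$. The score of a single outcome is $\nabla_{G_s}\ln q-\nabla_{G_s}\ln Z$. Given the state and all earlier outcomes, it has mean zero. The scores of different copies are therefore orthogonal. Moreover, $\nabla_{G_s}\ln Z$ does not depend on the outcome, so the conditional second moment of the score is at most
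\[
\int\frac qZ\,\|\nabla_{G_s}\ln q\|_F^2\,\mathrm d\mu\le4\ell_s^2\int\frac{|g_s|^2}q\,\mathrm d\mu ,
\]
where $0/0=0$.

Now introduce a \textit{probe} vector $u$. Given $\mathcal D_{t-1}$, choose one of the $n$ POVMs $\mu$ of round $t$ uniformly, and draw $u$ from the probability measure $\mu/d$. The probe is conditionally independent of the state given $\mathcal D_{t-1}$, and $\E[uu^\dagger|\mathcal D_{t-1}]=I/d$. From here on, $g_s$ and $q$ refer to the probe. We have shown that
\begin{equation}\label{eq:inc}
R_s^{(t)}\le R_s^{(t-1)}+\frac{4n\ell_s^2}{N_s}\,\E\frac{|g_s|^2}q .
\end{equation}

\textit{Step 2: the first round.} Here $u$ is independent of the state. Let $q_0=u^\dagger Pu/m_0$. Since $q\ge q_0+\ell_s|g_s|^2$, Jensen's inequality in the variable $|g_s|^2$ gives
\[
\E\frac{|g_s|^2}{q}\le N_s\,\E\frac1{q_0+\ell_s}.
\]
In case (a), $2q_0$ has the $\mathrm{Beta}(2,d-2)$ distribution, so $\E[1/q_0]=2(d-1)$. In case (b), $q_0$ has density at most $d$, and $d\ell_s\ge\eta$. Splitting at $q_0=1/d$ gives $\E[1/(q_0+\ell_s)]\le d+d\ln(1+1/\eta)$. In both cases, $\E[1/(q_0+\ell_s)]\le2d\Lambda$. By Eqs.~\eqref{eq:ell}--\eqref{eq:inc},
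\[
R_s^{(1)}\le8n\Lambda d\ell_s^2\le(\ell_s/\ell_1)^2 .
\]

\textit{Step 3: integration by parts.} Let $2\le t\le s$, and assume the lemma for round $t-1$. For fixed values of $\mathcal D_{t-1}$ and $u$, the vector $g_j$ is an orthogonal projection of $G_j$. It is standard Gaussian under the prior, and the gradient of $\ln\mathcal L_{t-1}$ with respect to it is $S_j^{(t-1)\dagger}u$. Let $F$ be a smooth $\mathbb R^{N_j}$-valued function of $(g_1,\dots,g_k)$, bounded and with bounded derivatives. Apply Gaussian integration by parts in $g_j$ to $F\mathcal L_{t-1}$, and then integrate over $\mathcal D_{t-1}$ and $u$. This gives
\[
\E[g_j\cdot F-\dv_{g_j}F]=\E[F\cdot S_j^{(t-1)\dagger}u].
\]
By the two properties of the probe, $\E|S_j^{(t-1)\dagger}u|^2=N_jR_j^{(t-1)}$. Hence
\begin{equation}\label{eq:ibp}
\big|\E[g_j\cdot F-\dv_{g_j}F]\big|\le\sqrt{N_jR_j^{(t-1)}\,\E|F|^2}.
\end{equation}
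We abbreviate
\[
h=g_{t-1},\quad g=g_s,\quad N'=N_{t-1},\quad N=N_s,\quad\gamma=\frac{\ell_s}{\ell_{t-1}},\quad z=|h|^2,\quad x=\E\frac1{z+\gamma}.
\]
Then $\eta\le\gamma\le1/2$. The induction hypothesis says that $R_{t-1}^{(t-1)}\le1$ and $R_s^{(t-1)}\le\gamma^2$.

\textit{Step 4: the probe cannot avoid layer $t-1$.} We claim that
\begin{equation}\label{eq:hardy}
x\le8\Lambda/N' .
\end{equation}
The argument is the classical vector-field proof of Hardy's inequality. In case (a), $N'\ge4$, and we take $F=h/(z+\gamma)$. Then
\[
\dv_hF\ge\frac{N'-2}{z+\gamma}\ge\frac{N'}{2(z+\gamma)},\qquad h\cdot F\le1,\qquad|F|^2\le\frac1{z+\gamma}.
\]
Equation~\eqref{eq:ibp} gives $N'x/2\le1+\sqrt{N'x}\le2+N'x/4$, which is the claim.

In case (b), $N'=2$, and we take
\[
F=\frac{\psi(z)\,h}{z+\gamma},\qquad\psi(z)=1+\ln\frac{z+\gamma}{\gamma(z+1)}\in[1,\sqrt\Lambda].
\]
Then $h\cdot F\le\sqrt\Lambda$ and $|F|^2\le\Lambda/(z+\gamma)$, while
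\[
\dv_hF=\frac{2\gamma\psi(z)+2z}{(z+\gamma)^2}-\frac{2z}{(z+\gamma)(z+1)}\ge\frac2{z+\gamma}-2 .
\]
Equation~\eqref{eq:ibp} gives $2x-2\le\sqrt\Lambda+\sqrt{2\Lambda x}\le\sqrt\Lambda+x+\Lambda/2$. So $x\le4\Lambda$, as claimed.

\textit{Step 5: the probe cannot align with layer $s$.} Put $\tilde q=z+\gamma(|g|^2+1)$. We have $q\ge\ell_{t-1}(z+\gamma|g|^2)$, and the function $y\mapsto y/(z+\gamma y)$ is nondecreasing. Therefore
\[
\ell_{t-1}\E\frac{|g|^2}q\le\E\frac{|g|^2+1}{\tilde q}\le\E\frac{|g|^2}{\tilde q}+x .
\]
Take $F=g/\tilde q$, for which $\dv_gF\le N/\tilde q$ and $|F|^2\le1/(\gamma\tilde q)$. Equation~\eqref{eq:ibp} with $j=s$ gives
\[
\E\frac{|g|^2}{\tilde q}\le Nx+\sqrt{N\gamma^2\cdot x/\gamma}\le2Nx+\gamma/4 .
\]
Using Eq.~\eqref{eq:hardy} and $N\ge N'$, we conclude that
\[
\ell_{t-1}\E\frac{|g|^2}q\le3Nx+\gamma/4\le25\Lambda N/N' .
\]
Finally, Eqs.~\eqref{eq:ell}--\eqref{eq:inc} give
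\[
R_s^{(t)}\le\left(\frac{\ell_s}{\ell_{t-1}}\right)^2+\frac{100\Lambda n\ell_s^2}{\ell_{t-1}N_{t-1}}\le\left(\frac14+\frac12\right)\left(\frac{\ell_s}{\ell_t}\right)^2 ,
\]
which completes the induction.
\end{proof}

\subsection{From information to Bures distance}

Write $m=m_k$ and $\ell=\ell_k=K\eps/(d\bar r)$. Let $Q$ project onto the orthogonal complement of the supports of layers $0,\dots,k-1$. Almost surely it has rank $d'$. Let $\Xi$ consist of those layers together with $(I-Q)G_k$. Given $\Xi$, the matrix $G=QG_k$ is a standard Gaussian $d'\times m$ matrix, and it determines $\rho$. Consider the event
\[
\mathcal E=\{\,d_B^2(\rho,\hat\rho)\le\eps,\quad Z\le2,\quad\|G\|_F^2\le20dm\,\}.
\]

\begin{lemma}\label{lem:ball}
Fix $\Xi$ and $\hat\rho$. If $K$ is large enough in terms of an upper bound on $d/d'$, then the set of $G$ for which $\mathcal E$ holds has Gaussian measure at most $e^{-10dm}$.
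\end{lemma}

\begin{proof}
We have $Z=Z_0+\ell\|G\|_F^2$, where $Z_0\ge1$ is determined by $\Xi$. Also $Q\rho Q=HH^\dagger$ with $H=\sqrt{\ell/Z}\,G$. The inverse of the map $G\mapsto H$ is
\[
G=\sqrt{Z_0/\ell}\;\frac{H}{\sqrt{1-\|H\|_F^2}} .
\]
It commutes with right multiplication by unitaries. Since $1-\|H\|_F^2=Z_0/Z$, the condition $Z\le2$ describes a ball in $H$. On this ball, the derivative of the inverse map has norm $Z^{3/2}/(Z_0\sqrt\ell)\le\sqrt{8/\ell}$.

Fix a point $G_*$ of the set, and let $G$ be any other. The corresponding states are within Bures distance $2\sqrt\eps$. By Eq.~\eqref{eq:bures}, so are their compressions by $Q$. Hence $\|H-H_*U\|_F\le2\sqrt\eps$ for some $m\times m$ unitary $U$. Using $\bar r\le4m$, we obtain
\[
\|G-G_*U\|_F^2\le32\eps/\ell\le128dm/K .
\]

Every such $U$ equals $e^{iA}$ for a Hermitian $A$ with $\|A\|\le\pi$, and the map $A\mapsto e^{iA}$ is $1$-Lipschitz in operator norm. By the usual volume argument, the unitaries have a $K^{-1/2}$-net in this norm with at most $(8\sqrt K)^{m^2}$ points. Since $\|G_*\|_F^2\le20dm$, our set is covered by that many Frobenius balls of radius $16\sqrt{dm/K}$.

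A ball of radius $b$ in $\mathbb R^{2p}$ has standard Gaussian measure at most $(b^2/2)^p/p!\le(eb^2/2p)^p$. With $p=d'm$ and $m\le d'$, the measure of our set is at most
\[
(8\sqrt K)^{m^2}\left(\frac{128e\,d}{Kd'}\right)^{d'm}\le\left(\frac{3000\,d}{\sqrt K\,d'}\right)^{d'm}.
\]
This is at most $e^{-10dm}$ for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix $K$ as in Lemma~\ref{lem:ball}, and assume Eq.~\eqref{eq:n}. We pass from Fisher information to mutual information, as in Ref.~\cite{Aras}, by the Gaussian logarithmic Sobolev inequality \cite{Gross}. It states that a probability measure with density $f$ relative to the standard Gaussian has relative entropy at most $\frac12\E_f|\nabla\ln f|^2$ with respect to that Gaussian. Apply it to the posterior of $G$ given $\Xi$ and $\mathcal D_k$, and average. By Lemma~\ref{lem:fisher},
\[
I(G:\mathcal D_k\,|\,\Xi)\le\tfrac12\E\|S_k^{(k)}\|_F^2\le dm .
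\]

The left side is the relative entropy between the true joint law of $(\Xi,G,\mathcal D_k)$ and the law in which $G$ is redrawn independently of $\mathcal D_k$, given $\Xi$. Under the second law, $\mathcal E$ has probability at most $e^{-10dm}$, by Lemma~\ref{lem:ball}. The data-processing inequality for the indicator of $\mathcal E$ therefore gives
\[
10dm\,\Pr(\mathcal E)\le dm+\ln2,\qquad\text{so}\qquad\Pr(\mathcal E)\le0.2 .
\]
By Markov's inequality, the events $Z>2$ and $\|G\|_F^2>20dm$ each have probability at most $0.1$. The protocol thus succeeds with probability at most $0.4<2/3$ on average over the ensemble, and hence on some state of rank at most $r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Haah} J.~Haah, A.~W.~Harrow, Z.~Ji, X.~Wu, and N.~Yu, \textit{Sample-optimal tomography of quantum states}, IEEE Trans.\ Inf.\ Theory \textbf{63}, 5628 (2017).

\bibitem{Huszar} F.~Husz\'ar and N.~M.~T.~Houlsby, \textit{Adaptive Bayesian quantum tomography}, Phys.\ Rev.\ A \textbf{85}, 052120 (2012).

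\bibitem{QFN} Y.~Quek, S.~Fort, and H.~K.~Ng, \textit{Adaptive quantum state tomography with neural networks}, arXiv:1812.06693 (2018).

\bibitem{Bagan} E.~Bagan, M.~A.~Ballester, R.~D.~Gill, R.~Mu\~noz-Tapia, and O.~Romero-Isart, Phys.\ Rev.\ Lett.\ \textbf{97}, 130501 (2006).

\bibitem{Mahler} D.~H.~Mahler, L.~A.~Rozema, A.~Darabi, C.~Ferrie, R.~Blume-Kohout, and A.~M.~Steinberg, \textit{Adaptive quantum state tomography improves accuracy quadratically}, Phys.\ Rev.\ Lett.\ \textbf{111}, 183601 (2013).

\bibitem{FO} S.~T.~Flammia and R.~O'Donnell, \textit{Quantum chi-squared tomography and mutual information testing}, Quantum \textbf{8}, 1381 (2024), arXiv:2305.18519.

\bibitem{Pereira} L.~Pereira, L.~Zambrano, J.~Cort\'es-Vega, S.~Niklitschek, and A.~Delgado, \textit{Adaptive quantum tomography in high dimensions}, Phys.\ Rev.\ A \textbf{98}, 012339 (2018).

\bibitem{Xiao} S.~Xiao \textit{et al.}, \textit{Unified formalism and adaptive algorithms for optimal quantum state, detector and process tomography}, arXiv:2509.05988 (2025).

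\bibitem{CHLLS} S.~Chen, B.~Huang, J.~Li, A.~Liu, and M.~Sellke, \textit{When does adaptivity help for quantum state learning?}, in Proc.\ 64th IEEE FOCS (2023), pp.~391--404, arXiv:2206.05265.

\bibitem{NZ} A.~Nayak and X.~Zhou, \textit{Optimal low-rank quantum state tomography with bounded-sample joint measurements}, arXiv:2609.10514 (2026).

\bibitem{Keskin} U.~Keskin, J.~Luo, M.~Majid, and M.~Radzihovsky, \textit{Tight lower bounds for state tomography with limited entanglement}, arXiv:2609.05718 (2026).

\bibitem{Guta} M.~Gu\c{t}\u{a}, J.~Kahn, R.~Kueng, and J.~A.~Tropp, \textit{Fast state tomography with optimal error bounds}, J.\ Phys.\ A \textbf{53}, 204001 (2020).

\bibitem{Perchet} V.~Perchet, P.~Rigollet, S.~Chassang, and E.~Snowberg, \textit{Batched bandit problems}, Ann.\ Statist.\ \textbf{44}, 660 (2016).

\bibitem{CGYZ} S.~Chen, W.~Gong, Q.~Ye, and Z.~Zhang, \textit{The log log jam in Gaussian state tomography}, arXiv:2607.12983 (2026).

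\bibitem{BJL} R.~Bhatia, T.~Jain, and Y.~Lim, \textit{On the Bures--Wasserstein distance between positive definite matrices}, Expo.\ Math.\ \textbf{37}, 165 (2019).

\bibitem{Struchalin} G.~I.~Struchalin, E.~V.~Kovlakov, S.~S.~Straupe, and S.~P.~Kulik, \textit{Adaptive quantum tomography of high-dimensional bipartite systems}, Phys.\ Rev.\ A \textbf{98}, 032330 (2018).

\bibitem{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart, \textit{Concentration Inequalities} (Oxford University Press, 2013).

\bibitem{Aras} E.~Aras, K.-Y.~Lee, A.~Pananjady, and T.~A.~Courtade, \textit{A family of Bayesian Cram\'er--Rao bounds, and inequalities for log-concave priors}, in Proc.\ IEEE ISIT (2019).

\bibitem{Gross} L.~Gross, \textit{Logarithmic Sobolev inequalities}, Amer.\ J.\ Math.\ \textbf{97}, 1061 (1975).

\end{thebibliography}

\end{document}
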